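\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We show that the Ricci-flat metrics on Calabi-Yau hypersurfaces need
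not be quantum chaotic. In every dimension $n\ge2$ there is an open
set of hypersurfaces for which a positive proportion of the gaps in
the Laplace spectrum are smaller than any power of the eigenvalue.
This rules out random matrix statistics. For $n\ge3$, in particular
for quintic threefolds, quantum ergodicity fails almost everywhere in
this set.
\end{abstract}

\title[Level clustering on Calabi-Yau hypersurfaces]{Level clustering
and failure of quantum ergodicity on Calabi-Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In this paper we study the eigenvalues $0=\lambda_0<\lambda_1\le\dots$
and the eigenfunctions of the Laplacian of the Ricci-flat metric on a
smooth hypersurface $X_F\subset\PP^{n+1}$ of degree $n+2$.
Afkhami-Jeddi, Ashmore and C\'ordova \cite{AAC} found numerically that
the spectra of K3 surfaces and quintic threefolds, averaged over a
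region in moduli, have the statistics of the Gaussian orthogonal
ensemble (GOE). They expect the same for all Calabi-Yau geometries of
real dimension greater than two with continuous moduli, and regard it
as evidence that the geodesic flow is ergodic (cf. also \cite{Ash}).
In the usual high energy formulation of quantum chaos \cite{BGS} the
problem is whether, for almost all $F$, the levels repel as in the GOE
and the eigenfunctions equidistribute.

We answer both questions in the negative. For every $n\ge2$ we find a
non-empty open set $\cU_n$ of equations with these properties
(Theorem~\ref{thm:main}):
\begin{itemize}
\item For every $F\in\cU_n$ a positive proportion of the gaps
  $\lambda_{j+1}-\lambda_j$ are $O(\lambda_j^{-N})$, however large $N$
  is. So every limiting spacing distribution has an atom at zero. The
  atom survives averaging over any ensemble which charges $\cU_n$.
\item If $n\ge3$, then for almost every $F\in\cU_n$ no orthonormal
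  basis of eigenfunctions on $X_F$ is quantum ergodic.
\end{itemize}

Both statements come from invariant tori of the geodesic flow. That
such tori and time reversal produce almost double eigenvalues is an
idea of Shnirelman \cite{Shn}, and the quasimodes we use are those of
Colin de Verdi\`ere, Lazutkin and Popov \cite{CdV,Laz,Pop}. The
argument against quantum ergodicity adapts the method of Hassell
\cite{Has} and Gomes \cite{Gom}. These results start from a nearly
integrable flow, and our task is to find one in a finite-dimensional
family of metrics which are not known explicitly. KAM theory was
applied to an explicit non-compact Ricci-flat metric, that of Atiyah
and Hitchin, by Wojtkowski \cite{Woj}. For closed geodesics on compact
Calabi-Yau manifolds see \cite{GD}.

We construct the tori by induction on $n$. A torus for a hypersurface
$D\subset\PP^n$ yields one far out in the Tian-Yau metric on
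$\PP^n\setminus D$, and by a theorem of Sun and Zhang \cite{SZ} this
metric bubbles off from hypersurfaces in $\PP^{n+1}$. The step
requires the polarization of $D$ to be topologically trivial on the
torus. To start the induction we find tori with this property on
quartic surfaces, using the collapse to semi-flat metrics
\cite{GW,GTZ}.

Our sets $\cU_n$ are found near degenerate hypersurfaces, and the
statements concern $j\to\infty$. Thus they do not conflict with the
computations of \cite{AAC}, which involve about a hundred eigenvalues.
We do not know whether the same phenomena occur in all of the moduli
space.

\begin{notations}
The following conventions are used throughout.
\begin{itemize}
\item $\cS_n$ is the space of forms $F$ of degree $n+2$ in $n+2$
  variables with smooth zero locus $X_F$, in its Euclidean topology.
  The Ricci-flat metric $g_F$ in the class $2\pi c_1(\mathcal O(1))$
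  depends smoothly on $F$.
\item The geodesic flow of $(M,g)$ is the flow of $H_g=|\xi|_g^2$ on
  $T^*M$, and $\Delta\ge0$ is the Laplacian on functions.
\item $\T^d=\R^d/2\pi\Z^d$, and $\langle\,\cdot\,\rangle$ is the mean
  over the angles.
\item $\nu\in\R^d$ is $(\gamma,\sigma)$-Diophantine if
  $|\nu\cdot k|\ge\gamma|k|^{-\sigma}$ for all $0\ne k\in\Z^d$.
\end{itemize}
\end{notations}

\section{The models: invariant tori for metrics on torus bundles}

\subsection{Twist tori}
Let $H$ be a smooth Hamiltonian with $d\ge2$ degrees of freedom. Let
$\Lambda$ be a smooth embedded invariant Lagrangian torus on which the
flow is smoothly conjugate to a linear flow with Diophantine frequency
$\nu$. In suitable symplectic coordinates $(\varphi,I)\in\T^d\times\R^d$
near $\Lambda=\{I=0\}$ we have
$$H=E+\nu\cdot I+\tfrac12Q(\varphi)I\cdot I+O(|I|^3).$$
The {\it torsion} $Q=\langle Q(\varphi)\rangle$ is well defined up to
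congruence.

\begin{defn}
We call $\Lambda$ a {\it twist torus} if $\det Q\ne0$. A twist torus
of a metric $g$ means one of $H_g$. A twist torus of a K\"ahler metric
is {\it neutral} if the K\"ahler class pulls back to zero in
$H^2(\Lambda,\R)$.
\end{defn}

The existence of such tori is not affected by rescaling the metric.
We will use the KAM theorem in the following standard form. See
\cite{Sal} for (1), \cite{Pos,Laz} for (2), and \cite{BHS,PT,Gom} for
the dependence on parameters.

\begin{thm}\label{thm:kam}
Let $\Lambda$ be a twist torus of $H_0$ with frequency $\nu$.
\begin{enumerate}
\item Every Hamiltonian which is $C^\infty$-close to $H_0$ near
  $\Lambda$ has a twist torus of frequency $\nu$ close to $\Lambda$.
  It is locally unique and depends smoothly on parameters.
\item Let $H_t$ be a smooth family and $\Lambda_t$ the tori from (1).
  For small $|t|$ there are a ball $B\subset\R^d$, a smooth family of
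  symplectic embeddings $\chi_t$ of $\T^d\times B$ into a prescribed
  neighborhood of $\Lambda$, and a smooth family of functions $K_t$ on
  $B$ whose gradients are embeddings, such that
  $H_t\circ\chi_t-K_t$ vanishes to infinite order along
  $$\T^d\times\cK_t,\qquad \cK_t=(\nabla K_t)^{-1}(\cD).$$
  Here $\cD\subset\nabla K_t(B)$ is a fixed compact set of
  $(\gamma,\sigma)$-Diophantine vectors which has $\nu$ as a density
  point. The torus of frequency $\nu$ in this family is $\Lambda_t$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lemma:basic}
Let $\Lambda\subset T^*M$ be a twist torus of a metric.
\begin{enumerate}
\item If $M\to M'$ is a finite Galois Riemannian covering, then the
  image of $\Lambda$ is a twist torus for $M'$.
\item $\Lambda$ is disjoint from its image under
  $R(x,\xi)=(x,-\xi)$.
\item Let $I_\Lambda\in\R^d=H^1(\Lambda,\R)$ be the class of
  $\xi\,dx$. Then $\nu\cdot I_\Lambda=2E$ and $QI_\Lambda=\nu$.
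\end{enumerate}
\end{lemma}
\begin{proof}
The flow on $\Lambda$ is minimal. So the image of $\Lambda$ under a
deck transformation, or under $R$, is either $\Lambda$ or disjoint
from it. A deck transformation preserving $\Lambda$ commutes with the
flow, hence acts on $\Lambda$ by a translation. Passing to the
quotient multiplies $\nu$ by a non-singular integral matrix and
changes $Q$ by a congruence. This gives (1). If $R\Lambda=\Lambda$,
then $R(\varphi)+\varphi$ is invariant under the flow, hence constant.
Then $R$ has a fixed point in $\Lambda$. But a point with $\xi=0$ is
an equilibrium, which gives (2).

For (3), one step of the Birkhoff normal form makes $Q(\varphi)$
constant. Write $\xi\,dx=(I+I_\Lambda)\,d\varphi+df$. Euler's identity
for $H_g$ becomes
$$(I+I_\Lambda+\partial_\varphi f)\cdot(\nu+QI)=2E+2\nu\cdot I+O(|I|^2).$$
Take the mean and compare the terms of degree $0$ and $1$.
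\end{proof}

Our models have several time scales, so their torsion degenerates.
The next lemma allows for this.

\begin{lemma}\label{lemma:loss}
There are $l,N$ and $\eta_0>0$, depending only on $d$, with the
following property. Let $0<\eta<\eta_0$, let $B$ be a ball of radius
$\eta$, and let $H=K(I)+P(\varphi,I)$ be smooth on $\T^d\times B$. If
$$\|K\|_{C^l}\le\eta^{-1},\qquad \|(\Hess K)^{-1}\|_{C^0}\le\eta^{-1},
\qquad \|P\|_{C^l}\le\eta^N,$$
then $H$ has a twist torus.
\end{lemma}
\begin{proof}
Put $\sigma=2d+3$, $l=4(\sigma+1)$ and $\gamma=\eta^l$. The image of
$\frac12B$ under $\nabla K$ contains a ball of radius $c\eta^3$. By
the usual measure estimate it contains a $(\gamma,d)$-Diophantine
vector $\nu$, which is also $(\gamma,\sigma)$-Diophantine.

Let $M_1=\max(1,\|K\|_{C^l})$ and $M_2=\|(\Hess K)^{-1}\|_{C^0}$. The
smallness condition in \cite[Theorem 4]{Kou} bounds $\|P\|_{C^l}$ by a
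fixed monomial in $\gamma,M_1,M_2$, so it holds if $N$ is large. That
theorem gives an invariant Lagrangian torus
$\varphi\mapsto(u(\varphi),v(\varphi))$ of class $C^{\sigma+1}$ and
frequency $\nu$. Its estimates give, for some $I_*\in B$,
$$\|Du-1\|_{C^0}+\|v-I_*\|_{C^0}=o\bigl((M_1M_2)^{-2}\bigr)
\quad\text{as }\eta\to0.$$
The torsion $\langle Du^{-1}\,\partial_I^2H(u,v)\,Du^{-T}\rangle$
therefore differs from $\Hess K(I_*)$ by $o(1/M_2)$, and is
invertible. Since $\nu$ has exponent $d$ and $\sigma+1>2d+3$, the
regularity theorem of \cite{Sal} shows that the torus is smooth.
\end{proof}

We will apply the lemma to Hamiltonians with a small parameter
$\delta$. For every $L$ we will write them as $K+P$, on a ball of
radius $\delta^a$, so that
\begin{equation}\label{eq:poly}
\|K\|_{C^l}+\|(\Hess K)^{-1}\|_{C^0}=O(\delta^{-a}),\qquad
\|P\|_{C^l}=O(\delta^{L-a}),
\end{equation}
with $a$ independent of $L$. Taking $\eta=\delta^{a+1}$ and $L$ large
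we then get a twist torus for all small $\delta$.

\subsection{A semi-flat metric}
Let $\tau$ be a holomorphic map from a plane domain $B$ to the upper
half plane, and $\varpi$ a holomorphic 1-form on $B$ without zeros.
They define the semi-flat metric (cf. \cite{GSVY,GW})
\begin{equation}\label{eq:sf}
g_{\tau,\varpi}=\Im\tau\,|\varpi|^2+\frac{|dx_1+\tau\,dx_2|^2}{\Im\tau}
\quad\text{on }B\times\T^2.
\end{equation}
Put $\kappa=(\tau-i)/(\tau+i)$, and introduce a local coordinate
$\zeta$ by $d\zeta=\varpi/(1-\kappa)$. Let $p$ be the momentum dual to
$\zeta$, let $m_1,m_2$ be dual to $x_1,x_2$, and set $\mu=m_2-im_1$.
We have $\Im\tau=(1-|\kappa|^2)/|1-\kappa|^2$ and
$m_2-\tau m_1=(\mu-\kappa\bar\mu)/(1-\kappa)$. So the geodesic
Hamiltonian is
\begin{equation}\label{eq:H}
H=\frac{|p|^2+|\mu-\kappa\bar\mu|^2}{1-|\kappa|^2}
=|\mu|^2+\frac{|p|^2-2\Re(\kappa\bar\mu^2)+2|\kappa|^2|\mu|^2}{1-|\kappa|^2}.
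\end{equation}

\begin{prop}\label{prop:sf}
Suppose that $\kappa(\zeta)=\zeta^{-2}+O(\zeta^{-6})$ is holomorphic
near $\zeta=\infty$. Then for every large $R_0$ the Hamiltonian
\eqref{eq:H} has a twist torus lying over the sector
$\{|\zeta|>R_0,\ |\arg\zeta|<\pi/3\}$.
\end{prop}
\begin{proof}
Put $\zeta=\delta^{-1}e^{\rho+i\theta}$. Then
\begin{gather*}
H=|\mu|^2+\delta^2\bigl(e^{-2\rho}(p_\rho^2+C)
+2\delta^2|\mu|^2e^{-4\rho}+O(\delta^4)\bigr),\\
C=p_\theta^2-2\Re(e^{-2i\theta}\bar\mu^2).
\end{gather*}
In this proof $O(\delta^r)$ in an expansion stands for $\delta^r$
times a function which is independent of $x_1,x_2$ and smooth in all
other variables up to $\delta=0$.

For $\mu=1$ the pendulum $C$ has a regular closed level curve
$\{C=0,\ |\theta|\le\pi/4\}$. Near this curve, and for $\mu$ near $1$,
we introduce its angle and action $(\alpha,A)$. By the
Liouville-Arnold theorem they become part of a symplectic coordinate
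system after a shift of $x_1,x_2$. Now $C=C(A,\mu)$ with
$\partial_AC>0$. Define $A_0(\mu)$ by $C=0$, let $k(\mu)>0$ be the
value of $\partial_AC$ there, and set
$$A=A_0(\mu)+\delta^2u,\qquad p_\rho=\delta b.$$
For bounded $u,\rho,b$ we get $H=|\mu|^2+\delta^4G$, where
$$G=G_0+O(\delta^2),\qquad
G_0=e^{-2\rho}(b^2+ku)+2|\mu|^2e^{-4\rho}.$$

Next we remove the angle $\alpha$. On functions independent of
$x_1,x_2$ the Poisson bracket is
$\delta^{-2}\{\ ,\ \}_{\alpha,u}+\delta^{-1}\{\ ,\ \}_{\rho,b}$.
Suppose that $G=\bar G+\delta^rR$ with $r\ge2$, where
$\bar G=G_0+O(\delta^2)$ is independent of $\alpha$. Since
$\partial_uG_0=ke^{-2\rho}\ne0$, we can solve
$$\partial_uG_0\cdot\partial_\alpha f=R-\langle R\rangle.$$
The time one map of the Hamiltonian $\delta^{r+2}f$ preserves $\mu$,
moves $\alpha,u,\rho,b$ by $O(\delta^r)$, and turns $G$ into
$\bar G+\delta^r\langle R\rangle+O(\delta^{r+1})$. After finitely many
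steps we have $G=\bar G(u,\rho,b,\mu,\delta)+O(\delta^L)$.

For $u<0$ the function $G_0$ has a non-degenerate minimum in the
$(\rho,b)$-plane. Near a small closed level curve around it let
$j=\frac1{2\pi}\oint b\,d\rho$ be the action of $\bar G$, and write
$\bar G=\Gamma(j,u,\mu,\delta)$. The function $\Gamma$ is smooth up to
$\delta=0$. The true action is $J=\delta j$. The passage to angles
conjugate to $(J,A,\mu)$ has a generating function of the form
$\delta S(\rho,j,u,\mu,\delta)$ with $S$ smooth (near turning points
one uses $b$ in place of $\rho$). So each of its derivatives is
bounded by a power of $\delta$ which does not depend on $L$. On a ball
of radius $\delta^3$ in the actions we obtain $H=K+P$ with
$$K=|\mu|^2+\delta^4\,\Gamma\Bigl(\frac J\delta,
\frac{A-A_0(\mu)}{\delta^2},\mu,\delta\Bigr),$$
and with the bounds \eqref{eq:poly} on $\|K\|_{C^l}$ and
$\|P\|_{C^l}$.

It remains to bound $(\Hess K)^{-1}$. In the coframe
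$(d\mu,\delta^2dj,\delta^2du)$ the Hessian of $K$ converges, as
$\delta\to0$, to $2|d\mu|^2\oplus\Hess_{j,u}\Gamma|_{\delta=0}$. So we
need a level curve at which the last block is invertible. Put
$y=-ku>0$ and $W^2=-8|\mu|^2\,\Gamma|_{\delta=0}$, with $W>0$. After a
shift of $\rho$ the curve $G_0=\Gamma$ is
$$b^2+W\cosh2\rho=y.$$
The harmonic part $b^2+2W\rho^2$ has frequency $2\sqrt{2W}$, and the
mean of $\frac23W\rho^4$ over its orbit of action $j$ is $j^2/2$.
Hence $y=W+2\sqrt{2W}\,j+\frac12j^2+O(j^3)$. Solving for $W$ we find
\begin{gather*}
W=y-2\sqrt{2y}\,j+\tfrac72j^2+O(j^3),\\
W^2=y^2-4\sqrt2\,y^{3/2}j+15\,yj^2+O(j^3).
\end{gather*}
At $j=0$ the Hessian of $W^2$ in $(y,j)$ has determinant
$60y-72y\ne0$. Thus any sufficiently small level curve will do, and
Lemma~\ref{lemma:loss} applies. On the resulting torus $\rho$ is
bounded and $|\theta|<\pi/3$.
\end{proof}

\subsection{The Calabi ansatz}
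Let $n\ge3$, and let $(D,g_D)$ be a compact K\"ahler manifold of
dimension $n-1$ whose K\"ahler form is the curvature of a Hermitian
line bundle. Let $S\to D$ be the unit circle bundle, with connection
form $\vartheta$. The Calabi ansatz is the metric
\begin{equation}\label{eq:calabi}
g_C=z\,g_D+V\,dz^2+V^{-1}\vartheta^2,\qquad V=\tfrac n2z^{n-1},
\end{equation}
on $S\times(0,\infty)$. Its geodesic Hamiltonian is
$p_z^2/V+Ve^2+\cE/z$. Here $e$ is the momentum of the circle action,
and $\cE$ is the squared $g_D$-norm of the horizontal part of a
covector.

We first look at the motion in $z$. For $q,\cE>0$ consider
\begin{equation}\label{eq:radial}
r^{1-n}b^2+q^2r^{n-1}+\cE/r,\qquad r>0,\ b\in\R.
\end{equation}
This function is proper and has a single critical point, so its other
level sets are closed curves. Let $\Gamma(j,q,\cE)$ be its value on
the curve with $\frac1{2\pi}\oint b\,dr=j$.

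\begin{lemma}\label{lemma:radial}
For every $s>0$ there are $j,q>0$ at which the Hessian of
$\Gamma(j,q,s^2)$ in the three variables $(j,q,s)$ is invertible.
\end{lemma}
\begin{proof}
Rescaling $r$ and $b$ shows that
$$\Gamma(j,q,s^2)=q^{2/n}s^{2-2/n}f(y),\qquad y=jq/s^2.$$
Let a dot denote $d/d\log y$, and put $\beta=\dot f/f$. The
logarithmic derivatives of $\Gamma$ with respect to $j,q,s$ are
$$\ell_1=\beta,\qquad \ell_2=\tfrac2n+\beta,\qquad
\ell_3=2-\tfrac2n-2\beta.$$
They are positive, because $\partial_j\Gamma$ is the frequency, while
$\partial_q\Gamma$ and $\partial_{\cE}\Gamma$ are the time averages of
$2qr^{n-1}$ and $1/r$. With $v=(1,1,-2)$ the Hessian is congruent to a
positive multiple of the matrix
$\ell_a\ell_b-\delta_{ab}\ell_a+\dot\beta v_av_b$. Since
$\sum\ell_a=2$ and $\sum v_a=0$, this matrix has determinant
$$\ell_1\ell_2\ell_3\Bigl(1-\dot\beta\sum_a\frac{v_a^2}{\ell_a}\Bigr)
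=\ell_1\ell_2\ell_3\,\frac{d}{d\log y}
\log\frac{y\,\ell_3^2}{\ell_1\ell_2}.$$
So it is enough to show that the positive function
$y\ell_3^2/\ell_1\ell_2$ of $y$ is not constant.

Take $q=\Gamma=1$ and let $\cE\to0$. Put $U=r^{n-1}+\cE/r$. The orbit
covers the interval $\{U\le1\}\subset(0,1)$, with time element
proportional to $r^{(n-1)/2}(1-U)^{-1/2}dr$. The function $1-U$ is
concave with maximum at least $1/2$, so $\int(1-U)^{-1/2}dr$ is
bounded. The period is bounded below. As $n\ge3$, it follows that the
time average of $1/r$ is bounded, and $\ell_3=O(\cE)$. Hence
$\ell_1\ell_2\to1-n^{-2}$. Also $j$ is bounded, so $y=O(1/\cE)$.
Therefore $y\ell_3^2/\ell_1\ell_2\to0$.
\end{proof}

\begin{prop}\label{prop:calabi}
Suppose that $g_D$ has a neutral twist torus. Let $g$ be a metric on
$S\times(z_1,\infty)$ such that, for some $\epsilon>0$ and all $k$,
\begin{equation}\label{eq:decay}
|\nabla^k_{g_C}(g-g_C)|_{g_C}=O\bigl(e^{-\epsilon z^{n/2}}\bigr).
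\end{equation}
Then $g$ has a twist torus.
\end{prop}
\begin{proof}
Let $\Lambda\subset T^*D$ be the given torus, with invariants
$E,\nu,Q$. The reduction of $T^*S$ at $e=0$ is $T^*D$. The group
$H^2(\Lambda,\Z)$ has no torsion, so neutrality says that the circle
bundle $\{e=0\}\to T^*D$ is trivial near $\Lambda$. By the equivariant
coisotropic neighborhood theorem, the coordinates $(\varphi,I)$ near
$\Lambda$ extend to symplectic coordinates $(\varphi,I,\psi,e)$ on
$T^*S$, for small $|e|$, in which the circle acts by translating
$\psi$.

The function $\cE$ is independent of $\psi$ and equals $H_{g_D}$ at
$e=0$. We put it into Birkhoff normal form, using generating functions
which are independent of $\psi$ and homogeneous in $(I,e)$. The first
of them has the form $ef(\varphi)$, and the only small divisors are
the numbers $\nu\cdot k$. For any $L\ge3$ we get
\begin{gather*}
\cE=\cE_L(I,e)+O(|(I,e)|^L),\\
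\cE_L(I,0)=E+\nu\cdot I+\tfrac12QI\cdot I+O(|I|^3).
\end{gather*}

For large $z_0$ set $z=z_0r$, $\delta^{-2}=\frac n2z_0^n$,
$b=\delta p_r$ and $q=e/\delta$. Then $z_0H_{g_C}$ is exactly
\eqref{eq:radial}. Replacing $\cE$ by $\cE_L$ makes it integrable. In
the actions $(J,e,I)$, where $J=j/\delta$, it becomes
$$K=\Gamma\bigl(\delta J,\ e/\delta,\ \cE_L(I,e)\bigr).$$
Choose $j_0,q_0$ by Lemma~\ref{lemma:radial} for $s=\sqrt E$, and work
on the ball of radius $\delta^2$ around $(j_0/\delta,\delta q_0,0)$.
There $|(I,e)|=O(\delta)$, and the error \eqref{eq:decay} is
$O(e^{-c/\delta})$. The passage to the conjugate angles has a
generating function of the form
$\delta^{-1}S_0(r,j,q,\cE_L(I,e))$, so its derivatives are bounded by
powers of $\delta$ independent of $L$. Hence $z_0H_g=K+P$ with the
bounds \eqref{eq:poly} on $\|K\|_{C^l}$ and $\|P\|_{C^l}$.

Put $s(I)=\cE_L(I,0)^{1/2}$. In the variables $(j,q,I)$ the Hessian of
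$K$ converges to that of $\Gamma(j,q,s(I)^2)$ at $(j_0,q_0,0)$, namely
\begin{equation}\label{eq:hess}
\Hess_{j,q,s}\Gamma\,(dj,dq,ds)
+\frac{\partial_s\Gamma}{2\sqrt E}
\Bigl(Q-\frac{\nu\otimes\nu}{2E}\Bigr),
\qquad ds=\frac{\nu\cdot dI}{2\sqrt E}.
\end{equation}
By Lemma~\ref{lemma:basic}(3) the $I$-space is the $Q$-orthogonal sum
$\R I_\Lambda\oplus\nu^\perp$. The second term of \eqref{eq:hess} has
$I_\Lambda$ in its kernel and is non-degenerate on $\nu^\perp$. The
first has $\nu^\perp$ in its kernel and is non-degenerate on the span
of $\partial_j,\partial_q,I_\Lambda$. So \eqref{eq:hess} is invertible,
and Lemma~\ref{lemma:loss} applies.
\end{proof}

\section{Quasimodes, gaps and eigenfunctions}

In this section $M$ is a closed connected $d$-manifold with a smooth
family of metrics $g_t$, and $\Lambda$ is a twist torus of $g_0$. We
derive the two spectral consequences of this assumption.

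\subsection{Quasimodes}
Take $\chi_t,K_t,\cK_t$ from Theorem~\ref{thm:kam}. By
Lemma~\ref{lemma:basic}(2) we may assume that the image of $\chi_t$ is
disjoint from its time reversal. We translate the actions so that
$\chi_t^*(\xi\,dx)-I\,d\varphi$ is exact, and shrink the ball $B$
slightly, keeping the sets $\cK_t$ in its interior. Let $m_0\in\Z^d$ be
the Maslov class of $\Lambda$. For $h>0$ put
$$\cM=\{m\in\Z^d+\tfrac14m_0: hm\in B\},\quad
\cM_t=\{m\in\cM:\dist(hm,\cK_t)\le d\cdot h\}.$$
Then $\#\cM=O(h^{-d})$. The cubes of side $h$ centered at the points
of $h\cM_t$ cover $\cK_t$. So $\#\cM_t\ge c_0h^{-d}$ for some $c_0>0$
and all small $h,|t|$.

We recall the construction of quasimodes (cf. \cite{CdV,Pop,Gom}) in
the form we need.

\begin{prop}\label{prop:quasi}
There are real functions $K^{(i)}_t(I)$, smooth in $(t,I)$, with the
following property. Fix $L$ and put
$$\mu_m(t)=K_t(hm)+\sum_{0<i<L}h^iK_t^{(i)}(hm),\qquad m\in\cM.$$
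For small $h,|t|$ and any subset $\cM'\subset\cM_t$, the operator
$h^2\Delta_t$ has at least $2\#\cM'$ eigenvalues within distance
$h^{L-d}$ of the set $\{\mu_m(t):m\in\cM'\}$.
\end{prop}
\begin{proof}
The functions $e_m=(2\pi)^{-d/2}e^{im\cdot\varphi}$,
$m\in\Z^d+\frac14m_0$, form an orthonormal basis of sections of a flat
line bundle on $\T^d$. The map $\chi_t$ is quantized by a smooth
family of semiclassical Fourier integral operators $U$ from such
sections to $L^2(M)$, microlocally unitary over $\T^d\times B$
(cf. \cite{CdV,Pop}). By Egorov's theorem $U^*h^2\Delta_tU$ has there
a real Weyl symbol
$$H_t\circ\chi_t+hp_1+h^2p_2+\cdots.$$

Call a symbol flat if it vanishes to infinite order along
$\T^d\times\cK_t$. Thus $H_t\circ\chi_t-K_t$ is flat. Composing $U$
with $\exp(\pm\sqrt{-1}\,h^{i-1}\operatorname{Op}_h(a))$, for real
$a$, leaves the terms of order less than $i$ unchanged. It subtracts
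$\nabla K_t\cdot\partial_\varphi a$ from $p_i$, up to a flat symbol.
Let $\psi$ be smooth and even, equal to $0$ near $0$ and to $1$
outside $(-\frac12,\frac12)$, and take
$$a=\sum_{k\ne0}\hat p_i(k,I)\,e^{\sqrt{-1}\,k\cdot\varphi}\,
\frac{\psi(\gamma^{-1}|k|^\sigma\,\nabla K_t\cdot k)}
{\sqrt{-1}\,\nabla K_t\cdot k}.$$
The series converges with all derivatives in $(t,\varphi,I)$, and each
cutoff equals $1$ near $\cK_t$. So $p_i$ is replaced by
$K_t^{(i)}:=\langle p_i\rangle$ plus a flat symbol. We do this for
$i=1,\dots,L-1$ and set $u_m=Ue_m$. An operator with flat symbol sends
$e_m$, $m\in\cM_t$, to $O(h^\infty)$. Hence
$$\|(h^2\Delta_t-\mu_m(t))u_m\|=O(h^L),\qquad m\in\cM_t,$$
uniformly in $m$ and $t$.

The complex conjugates $\bar u_m$ satisfy the same estimate. They are
microlocalized in the time reversal of the image of $\chi_t$. So the
$u_m$ and $\bar u_m$ together are orthonormal up to $O(h^\infty)$. Let
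$\Pi$ be the spectral projector onto the eigenvalues in the statement.
For $m\in\cM'$ the vectors $(1-\Pi)u_m$ and $(1-\Pi)\bar u_m$ have norm
$O(h^d)$. Thus $1-\Pi$ has norm $O(h^{d/2})$ on the span of these
$u_m,\bar u_m$, and $\Pi$ is injective there.
\end{proof}

\subsection{Small gaps}
We apply this first to a constant family.

\begin{prop}\label{prop:gaps}
If $(M,g)$ has a twist torus, then there is $c>0$ such that for all $N$
\begin{equation}\label{eq:gaps}
\liminf_{J\to\infty}\frac1J\,
\#\{1\le j\le J:\ \lambda_{j+1}-\lambda_j\le\lambda_j^{-N}\}\ge c.
\end{equation}
\end{prop}
\begin{proof}
Consider the union of the closed intervals of radius $h^{L-d}$ around
the points $\mu_m$, $m\in\cM_0$. Each of its components has length
$O(h^{L-2d})$. A component formed by $k$ of the intervals contains at
least $2k$ eigenvalues of $h^2\Delta$, and hence at least $k$ gaps.
So $\Delta$ has at least $c_0h^{-d}$ gaps of size $O(h^{L-2d-2})$ below
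$Ch^{-2}$, where $c_0$ and $C$ do not depend on $L$. By Weyl's law
there are $O(h^{-d})$ eigenvalues in this range. Now take
$L>2N+2d+2$, and let $h$ be a suitable fixed multiple of $J^{-1/d}$.
\end{proof}

\subsection{Variation of the eigenvalues}
An orthonormal basis of eigenfunctions $\phi_j$ is {\it quantum
ergodic} if, for every classical pseudodifferential operator $A$ of
order zero with principal symbol $\sigma_A$,
$$\frac1J\sum_{j\le J}\Bigl|(A\phi_j,\phi_j)-\int_{S^*M}\sigma_A\Bigr|
\to0.$$
The integral is taken against the Liouville probability measure.

Assume from now on that the volume form of $g_t$ is independent of
$t$. By the min-max principle the functions $\log\lambda_j(t)$,
$j\ge1$, are uniformly Lipschitz. So at almost every $t$ all of them
are differentiable. At such $t$ we have
$\lambda_j'=(\Delta_t'\phi,\phi)$ for {\it every} unit eigenfunction
$\phi$ of $\lambda_j$. Indeed, consider the eigenvalues of $\Delta_t'$
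compressed to the eigenspace. The right derivatives of the ordered
eigenvalues list them in increasing order, and the left derivatives in
decreasing order. So they all coincide.

The symbol $H_t'/H_t$ of $\Delta_t'\Delta_t^{-1}$ has mean zero on each
cotangent sphere, because $g_t'$ is trace free. Thus, outside a null
set of $t$, the existence of a quantum ergodic basis implies
\begin{equation}\label{eq:slow}
\text{all }\lambda_j'(t)\text{ exist, and}\quad
\frac1J\sum_{1\le j\le J}\frac{|\lambda_j'(t)|}{\lambda_j(t)}\to0.
\end{equation}
As in \cite{Has,Gom}, we compare this with the speed of the $\mu_m$.

\begin{prop}\label{prop:qe}
Let $E(t)$ be the energy of the torus $\Lambda_t$ of fixed frequency
$\nu$. If $E'(0)\ne0$, then \eqref{eq:slow} fails for almost every $t$
near $0$.
\end{prop}
\begin{proof}
Let $I(t)$ be the action of $\Lambda_t$. Then $E(t)=K_t(I(t))$, and
$\nu\cdot I(t)=2E(t)$ by Lemma~\ref{lemma:basic}(3). Differentiating
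gives $(\partial_tK_t)(I(t))=-E'(t)$. Since $\nu$ is a density point
of $\cD$, we can shrink $B$, $\cD$ and the range of $t$ so that
$|\partial_tK_t|\ge3b>0$ on $B$, while $c_0$ stays positive. Take
$L=2d+1$. For small $h$ we have $|\mu_m'|\ge2b$ for all $m\in\cM$.

Put $f_j=h^2\lambda_j$. By Weyl's law the eigenvalues given by
Proposition~\ref{prop:quasi} have indices $j\le C_1h^{-d}$. We
consider only these indices, and for them $|f_j'|\le C$.

Suppose that \eqref{eq:slow} holds on a set of positive measure. Given
$\epsilon>0$, choose an interval $T$ in which this set has relative
measure at least $1-\epsilon$. By dominated convergence,
$$\sum_j\int_T|f_j'|\le C\epsilon|T|h^{-d}$$
for small $h$, with $C$ independent of $\epsilon$ and $T$. Let
$S_j\subset T$ be the set where the uncentered maximal function of
$|f_j'|1_T$ exceeds $b$. The Hardy-Littlewood inequality gives
$\sum_j|S_j|\le C\epsilon|T|h^{-d}$.

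For $t,t'\in T\setminus S_j$ we have $|f_j(t)-f_j(t')|\le b|t-t'|$.
Hence, for each $j$ and $m$, the set
$$\{t\in T\setminus S_j:\ |f_j(t)-\mu_m(t)|\le h^{d+1}\}$$
has diameter at most $2h^{d+1}/b$. There are $O(h^{-2d})$ pairs
$(j,m)$. On the other hand, by Proposition~\ref{prop:quasi}, at every
$t\in T$ at least $c_0h^{-d}$ of the $f_j(t)$ are within $h^{d+1}$ of
some $\mu_m(t)$. Integrating over $T$ we obtain
$$c_0|T|h^{-d}\le C\epsilon|T|h^{-d}+Ch^{1-d}.$$
This is false if first $\epsilon$ and then $h$ are chosen small.
\end{proof}

\section{Spectra of Calabi-Yau hypersurfaces}

\subsection{Quartic surfaces}
For distinct $a_1,a_2,a_3\in\C\setminus\{0,1\}$ let
$\pi:Y_a\to\PP^1$ be the elliptic K3 surface
\begin{equation}\label{eq:legendre}
y^2=(w-a_1)(w-a_2)(w-a_3)\cdot x(x-1)(x-w),
\end{equation}
with base coordinate $w$. It has fibers of type $I_0^*$ at the $a_i$
and of type $I_2$ at $0,1,\infty$. We will obtain our quartics from
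these surfaces by hyperk\"ahler rotation, and this requires a
condition on the periods. For the facts on K3 surfaces used below see
\cite{Huy}.

\begin{lemma}\label{lemma:periods}
There are triples $a$ arbitrarily close to $(\frac12,\frac12,\frac12)$
such that $Y_a$ has a holomorphic 2-form $\Omega$ for which
$[\Re\Omega]$ is a primitive integral class of square $4$.
\end{lemma}
\begin{proof}
Put $c(u)=u^3-u-\epsilon$ and consider the Weierstrass family
$$y^2=x\bigl(x-c(u)\bigr)\bigl(x-c(u)(w_0+\eta u)\bigr)$$
over a small ball around $(\epsilon,w_0,\eta)=(0,\frac12,0)$. Its
members are K3 surfaces with rational double points. For $\eta\ne0$
the substitution $w=w_0+\eta u$ identifies the resolution with a
surface $Y_a$, where all $a_i$ are close to $\frac12$. For $\eta=0$ the
resolution is the Kummer surface of the product of the elliptic curves
$v^2=c(u)$ and $y^2=x(x-1)(x-w_0)$, and it has four fibers of type
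$I_0^*$. The Picard number is at least $17$ in the first case and at
least $18$ in the second. At the center both curves are $\C/\Z[i]$.
There the transcendental lattice has an orthogonal basis $v_1,v_2$
with $v_1^2=v_2^2=4$, and the period is $[v_1+iv_2]$.

After a finite base change the family has a simultaneous resolution
\cite{Art}, over an irreducible 3-dimensional germ $(Z,0)$. We mark it
by the cohomology of the central surface. Let $T$ be the orthogonal
complement of the Picard lattice of a very general member. It has rank
at most $5$ and contains $v_1,v_2$. The period map sends $Z$ to the
smooth quadric in $\PP(T\otimes\C)$, of dimension at most $3$.

Suppose that a point of $Z$ has the same period as $0$. The algebraic
classes of square $-2$ orthogonal to the fiber and the zero section
then span $D_4^{\oplus4}$. For $\eta\ne0$ they span
$D_4^{\oplus3}\oplus A_1^{\oplus3}$, so we must have $\eta=0$. The
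Picard number is $20$, so both elliptic curves have complex
multiplication. This leaves countably many points. Hence the fiber of
the period map through $0$ is discrete, and the map germ is finite. It
follows that $T$ has rank $5$ and that every neighborhood of $0$ maps
onto a neighborhood of $[v_1+iv_2]$.

Now take $v\in T\otimes\R$ close to $v_2$, with $v\cdot v_1=0$ and
$v^2=4$, and otherwise very general. Then $[v_1+iv]$ is the period of
a point near $0$. No non-zero vector of $T$ is orthogonal to both
$v_1$ and $v$. So the Picard number at this point is $17$, and
$\eta\ne0$. We take $\Omega$ in the class $v_1+iv$.
\end{proof}

We need the following description of collapsing Ricci-flat metrics. It
is contained in \cite[Sections 3 and 4]{GTZ}, with the fibers stretched
by an integer factor (cf. also \cite{GW,HT}).

\begin{thm}\label{thm:gtz}
Let $\pi:Y\to\PP^1$ be an elliptic K3 surface with a section, with
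fiber class $f$, and let $A$ be an ample class. Let $B\subset\PP^1$ be
a simply connected domain whose closure contains no critical values.
Let $\varpi,\tau\varpi$ be the periods of a holomorphic 2-form along
the fibers over $B$. Fix $s>0$, and let $g_N$ be the Ricci-flat metric
in the class $sf+N^{-2}A$. Let $\psi_N$ be the self-covering of
$\pi^{-1}(B)=B\times\T^2$ given by fiberwise multiplication by $N$,
followed by translation by a suitable fixed holomorphic section. Then
$$\psi_N^*g_N\to c_1s\,\Im\tau\,|\varpi|^2
+c_2\,\frac{|dx_1+\tau\,dx_2|^2}{\Im\tau}$$
smoothly on compact sets, where $c_1,c_2>0$ are independent of $s$.
\end{thm}

\begin{prop}\label{prop:quartic}
There is a smooth quartic surface $X_F$ such that $g_F$ has a neutral
twist torus.
\end{prop}
\begin{proof}
Let $\Phi(w)={}_2F_1(\frac12,\frac12;1;w)$. Near $w=\frac12$ the period
lattice of the Legendre curve is spanned by constant multiples of
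$\Phi(w)$ and $i\Phi(1-w)$, with a common constant. So for $Y_a$ we
can take
$$\tau=i\,\frac{\Phi(1-w)}{\Phi(w)},\qquad
\varpi_a=\frac{C\,\Phi(w)\,dw}{\sqrt{(w-a_1)(w-a_2)(w-a_3)}},$$
with any $C\ne0$. Let $\varpi_*$ be the form obtained by setting all
$a_i=\frac12$. For the pair $(\tau,\varpi_*)$ we have
$$\kappa=\frac{\Phi(1-w)-\Phi(w)}{\Phi(1-w)+\Phi(w)},\qquad
d\zeta=\frac C2\,\frac{\Phi(1-w)+\Phi(w)}{(w-\frac12)^{3/2}}\,dw.$$
As a function of $w-\frac12$, the first is odd with a simple zero, and
the numerator of the second is even and non-zero at $w=\frac12$. Hence
a primitive $\zeta$ is $(w-\frac12)^{-1/2}$ times an even unit. For a
suitable $C$ we get $\kappa=\zeta^{-2}+O(\zeta^{-6})$.

A remote sector $|\arg\zeta|<\pi/3$ maps injectively to the $w$-plane.
So by Proposition~\ref{prop:sf} the metric $g_{\tau,\varpi_*}$ has a
twist torus over a simply connected domain $B$, relatively compact in
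a small punctured disc around $\frac12$. By Theorem~\ref{thm:kam}(1)
the same is true of $g_{\tau,\varpi_a}$ when the $a_i$ are close to
$\frac12$. We fix such a triple as in Lemma~\ref{lemma:periods}.

Choose $s$ in Theorem~\ref{thm:gtz} so that the limit is a multiple of
$g_{\tau,\varpi_a}$. For large $N$ the metric $\psi_N^*g_N$ has a twist
torus. By Lemma~\ref{lemma:basic}(1) so does $g_N$, and this torus
$\Lambda$ lies over $\pi^{-1}(B)$.

Rescale $g_N$ so that its K\"ahler class has square $4$. Its K\"ahler
form, $\Re\Omega$ and $\Im\Omega$ are then a hyperk\"ahler triple. So
the same metric is K\"ahler for another complex structure, with
K\"ahler form $\Re\Omega$. This makes it a K3 surface with a primitive
polarization of degree $4$. The set $\pi^{-1}(B)$ retracts onto a
fiber, and $\Omega$ vanishes on fibers. Hence $\Lambda$ is neutral.

An arbitrarily small polarized deformation of this surface has Picard
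number one, and is therefore a smooth quartic. The Ricci-flat metric
varies smoothly, so the torus persists and remains neutral.
\end{proof}

\subsection{Induction on the dimension}
Let $n\ge3$, and let $D=\{F_D(x_1,\dots,x_{n+1})=0\}$ be a smooth
hypersurface of degree $n+1$ in $\PP^n=\{x_0=0\}\subset\PP^{n+1}$. Tian
and Yau \cite{TY} constructed a complete Ricci-flat metric $g_{TY}$ on
$\PP^n\setminus D$. Up to a constant factor and a diffeomorphism it
satisfies \eqref{eq:decay} outside a compact set, where $g_D$ is the
Ricci-flat metric in the class $2\pi c_1(\mathcal O_D(n+1))$. See
\cite{Hei} and \cite[Section 3]{HSVZ}.

For a general form $f$ of degree $n+2$ consider the pencil
$$F_t=x_0\,(x_0^{n+1}+F_D)+tf,\qquad 0<t\ll1.$$
The hypersurfaces $X_{F_t}$, the two components of $X_{F_0}$, their
intersection $D$, and $D\cap\{f=0\}$ are all smooth. These are the
hypotheses of \cite{SZ}. Near a compact domain
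$Z\subset\PP^n\setminus D$ the pencil is a smooth family, and a smooth
trivialization gives embeddings $\iota_t:Z\to X_{F_t}$.

\begin{thm}[Sun and Zhang]\label{thm:sz}
There are constants $s_t>0$ such that
$s_t\,\iota_t^*g_{F_t}\to g_{TY}$ smoothly on $Z$ as $t\to0$.
\end{thm}

This is the end bubble of \cite[Theorem 1.1(3d)]{SZ}. The
identifications are those of the gluing construction in
\cite[Section 7]{SZ}, and convergence of the higher derivatives follows
by elliptic regularity. We may take $s_t$ smooth in $t$, by normalizing
the volume of a fixed domain. Note that $s_t\to\infty$, since the
volume of $g_{F_t}$ is constant and that of $g_{TY}$ is infinite.

\begin{prop}\label{prop:induction}
For every $n\ge2$ there is $F\in\cS_n$ such that $g_F$ has a neutral
twist torus. If $n\ge3$ we can arrange in addition that the energy of
its continuation with fixed frequency has non-zero differential at $F$,
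as a function on $\cS_n$.
\end{prop}
\begin{proof}
The case $n=2$ is Proposition~\ref{prop:quartic}. Let $n\ge3$, and
choose $D$ of dimension $n-1$ with a neutral twist torus. By
Proposition~\ref{prop:calabi} the metric $g_{TY}$ has a twist torus,
say of frequency $\nu$ and energy $E_*>0$. Choose the domain $Z$ so
that its interior contains the projection of the torus, and so that it
is a deformation retract of $\PP^n\setminus D$.

By Theorems~\ref{thm:sz} and \ref{thm:kam}(1), for small $t$ the
metrics $s_tg_{F_t}$ have a smooth family of twist tori of frequency
$\nu$ over $\iota_t(Z)$, whose energies tend to $E_*$. They are
neutral, because $H^2(\PP^n\setminus D,\R)=0$ for $n\ge3$ by the
Lefschetz theorem.

Multiplying the covectors by $s_t^{-1}$ we get twist tori of $g_{F_t}$,
again of frequency $\nu$. Their energies are $(E_*+o(1))/s_t$. This
positive function of $t$ tends to zero, so its derivative is non-zero
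at some $t$. We take $F=F_t$.
\end{proof}

\subsection{Level spacings and equidistribution}
By Weyl's law $j\sim C_n\lambda_j^n$ on $X_F$, with $C_n$ independent
of $F$. The unfolded gaps and their distributions are
$$\sigma_j=C_n(\lambda_{j+1}^n-\lambda_j^n),\qquad
P_{F,J}=\frac1J\sum_{j=1}^J\delta_{\sigma_j}.$$
The GOE spacing law has a continuous density which vanishes at $0$.

\begin{thm}\label{thm:main}
For every $n\ge2$ there is a non-empty open set $\cU_n\subset\cS_n$
with the following properties.
\begin{enumerate}
\item For every $F\in\cU_n$ there is $c>0$ such that the spectrum of
  $(X_F,g_F)$ satisfies \eqref{eq:gaps} for all $N$. In particular,
  every weak limit of $P_{F,J}$ as $J\to\infty$ has an atom at $0$.
\item Let $\mathsf m$ be a Borel probability measure on $\cS_n$ with
  $\mathsf m(\cU_n)>0$, for instance any measure of full support. Then
  every weak limit of $\int P_{F,J}\,d\mathsf m(F)$ has an atom at $0$.
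\item If $n\ge3$, then for Lebesgue almost every $F\in\cU_n$ the
  Laplacian of $g_F$ has no quantum ergodic basis of eigenfunctions.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\cU_n$ be a small ball around the point given by
Proposition~\ref{prop:induction}. By Theorem~\ref{thm:kam}(1) every
$g_F$, $F\in\cU_n$, has a twist torus, and Proposition~\ref{prop:gaps}
gives \eqref{eq:gaps}. Along the gaps counted there with $N=n$ we have
$\sigma_j\to0$. So the measurable function
$$c(F)=\inf_{k\ge1}\ \liminf_{J\to\infty}P_{F,J}([0,1/k])$$
is positive on $\cU_n$, which proves (1). By Fatou's lemma a weak limit
in (2) gives mass at least $\int c\,d\mathsf m>0$ to every interval
$[0,1/k]$, and hence to $\{0\}$.

Let $n\ge3$. The total volume of $g_F$ is constant. So by Moser's
theorem we can trivialize the family over $\cU_n$ in such a way that
the volume form is independent of $F$. After shrinking $\cU_n$ there is
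a real direction in which the derivative of the energy of the twist
torus vanishes nowhere. Consider the Borel set of those $F\in\cU_n$ at
which \eqref{eq:slow} holds for the derivatives in this direction. By
Proposition~\ref{prop:qe} it meets every line of this direction in a
null set, so it is null by Fubini's theorem. The set where one of the
locally Lipschitz functions $\lambda_j(F)$ is not differentiable is
null as well. Outside these two sets there is no quantum ergodic
basis.
\end{proof}

\begin{remark}
The tori of Theorem~\ref{thm:kam}(2), together with their dilations,
meet the unit cotangent bundle of $X_F$ in an invariant set of positive
measure. In our construction this set lies over a proper closed subset
of $X_F$. Thus for $F\in\cU_n$, and in particular on an open set of
quintic threefolds, the geodesic flow is not ergodic either.
\end{remark}

\end{document}
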